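\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Et}{\overline{\mathbb{E}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diffmu}{\mathrm{Diff}_{\mu}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
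\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[The completion of area-preserving diffeomorphisms]{The metric completion of the group of area-preserving diffeomorphisms of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The kinetic energy of an ideal fluid defines a distance on the group of volume-preserving diffeomorphisms. For a three-dimensional cube the completion in this distance consists of all measure-preserving maps. We identify the completion for every closed oriented surface. Its points are determined by the braids that almost all finite sets of fluid particles trace out. The distance between two points is exactly the infimum of the lengths of the measurable flows with $L^2$ velocity that turn one braid into the other. In particular, a rough flow that respects the braiding cannot improve on smooth ones. The proof reconstructs a diffeomorphism from the braid of finitely many random particles, and this also gives a test for which braids belong to the completion.
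\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The geometric study of ideal fluids began with Arnold \cite{A}, who identified solutions of the Euler equations with geodesics of the kinetic energy metric on the group $\Diffmu(M)$ of volume-preserving diffeomorphisms. This metric defines the right-invariant distance
\begin{equation}\label{dist}
\dist(\phi,\phi')=\inf\int_0^1\|u_t\|_{L^2}\,dt,
\end{equation}
where $u$ runs over the velocity fields of smooth paths from $\phi$ to $\phi'$. The group is not complete in this distance, and one would like to know what the missing fluid configurations are.

For a cube of dimension at least three the answer is due to Shnirelman \cite{Sh85,Sh94}. The completion consists of all measure-preserving maps, so a limit configuration remembers where each particle has gone and nothing else. In two dimensions it must remember more, because trajectories become braided. Khesin, Lenells, Misio\l ek and Preston record the two-dimensional completion as unknown in \cite[Section 3.2]{KLMP}.

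In this paper we determine it for every closed oriented Riemannian surface $M$. By a \emph{motion} we mean a measurable incompressible flow with a square-integrable velocity field. No continuity or injectivity in the space variable is assumed. Almost every finite set of particles in a motion moves without collisions and so traces out a braid. We call the collection of these finite braids the \emph{braid of the motion}.

Our main result, Theorem \ref{thm:completion}, has three parts. First, two smooth flows of finite energy on $0\le t<1$ converge to the same point of the completion if and only if they have the same braid.\footnote{On the sphere and the torus one must either pass to the universal cover of the group, as we do, or divide by its fundamental group. See Remark \ref{rem:cover}.} Second, the identification is an isometry: the distance between two points equals the infimum of the lengths of the motions that turn one braid into the other. Third, a braid belongs to the completion exactly when it is the limit of certain explicit diffeomorphisms built from finitely many of its strands, chosen at random. No fixed number of strands is enough to distinguish the points of the completion (Example \ref{ex:brunnian}).

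The isometry rests on a smoothing theorem with no loss of length. If a motion has the braid of a diffeomorphism $\phi$, then its length is at least $\dist(e,\phi)$, however irregular the motion may be (Theorem \ref{thm:nogap}). For instance, the infimum in \eqref{dist} does not change if paths of homeomorphisms are allowed (Corollary \ref{cor:homeo}).

Mollifying the velocity field does not prove this, since it gives no control of the endpoint. Instead we follow $N$ random particles and use the heat flow to inflate each of them to a parcel of area almost $1/N$. The fluid between the parcels has almost no mass and can be untangled at almost no cost. As a result the final configuration essentially depends only on the braid of the $N$ particles (Section \ref{sec:construction}). We then show that the velocity of the inflated flow converges strongly in $L^2$ to that of the given motion (Sections \ref{sec:one} and \ref{sec:random}). Close encounters of two particles cause a logarithmic divergence in this step. It is removed by a winding estimate, proved in the Appendix.

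%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries: motions, braids and the heat kernel}

Throughout, $M$ is a closed connected oriented Riemannian surface with distance $d$ and area form $\mu$ of total mass one, and $J$ is rotation by $\pi/2$. We embed $M$ isometrically in a Euclidean space, where tangent vectors at different points can be subtracted. The norm of $L^2(\mu)$ is $\|\cdot\|$. We write $\D$ for the universal cover of the identity component of $\Diffmu(M)$, with the distance \eqref{dist}. Paths of class $H^1$ in time and smooth in space may be used in \eqref{dist}, as one sees by mollifying in time.

\subsection{Motions and braids}

A \emph{motion} is a measurable family of $H^1$ paths $t\mapsto\eta_t(a)\in M$, $0\le t\le1$, labelled by $a\in M$, such that each map $\eta_t$ preserves $\mu$ and
$$
\dot\eta_t=u_t\circ\eta_t\quad\text{almost everywhere, for some vector field }u\in L^2([0,1]\times M).
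$$
Its length is $L(\eta)=\int_0^1\|u_t\|\,dt$. Motions can be reversed, and if $\xi_0=\eta_1$ they can be concatenated to a motion $\eta*\xi$.

\begin{lemma}\label{lem:collision}
Let $\gamma,\gamma'$ be independent random paths in $M$ or in $\R^2$ with finite expected energy, whose positions have densities bounded uniformly in time. Then almost surely $\gamma(t)\ne\gamma'(t)$ for all $t$.
\end{lemma}

\begin{proof}
The function $(1-d(\gamma,\gamma')/\delta)_+$ equals $1$ at a collision. Its expected initial value is $O(\delta^2)$. By independence its expected total variation is $O(\delta)$. Let $\delta\to0$.
\end{proof}

Thus almost every $N$-tuple of labels gives a path in the space $\Conf_N$ of ordered configurations of $N$ distinct points. Two motions \emph{have the same braid}, written $\eta\sim\eta'$, if for every $N$ and almost every $N$-tuple these paths are homotopic with fixed endpoints. Let $\Br(M)$ be the set of classes $[\eta]$ of motions with $\eta_0=\mathrm{id}$, and put
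\begin{equation}\label{distBr}
\dist_{\Br}([\eta],[\eta'])=\inf\{L(\xi):\ \eta*\xi\sim\eta'\}.
\end{equation}
This is finite and symmetric and satisfies the triangle inequality. If it vanishes, choose competitors $\xi^k$ with $\sum L(\xi^k)<\infty$. For almost every label the length of the trajectory of $\xi^k$ tends to zero. Hence $\eta_1=\eta_1'$, and almost every $N$-tuple traces a contractible loop under $\xi^k$ for large $k$. So $\eta\sim\eta'$, and \eqref{distBr} is a metric.

Every $\phi\in\D$ is represented by a smooth path $\phi_t$, and so has a well-defined braid $[\phi]\in\Br(M)$.

\subsection{The heat kernel}

Let $G_r(x,z)$ be the kernel of $e^{r^2\Delta/2}$, so that $r$ is a length and $\partial_rG_r=r\Delta G_r$. Put
$$
f=-\log G_r(x,z),\qquad \zeta=d(x,z)/r .
$$
We use the following facts for $r$ in a bounded range:
\begin{gather}
C^{-1}r^{-2}e^{-\zeta^2}\le G_r\le Cr^{-2}e^{-\zeta^2/4},\label{G1}\\
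|\nabla_x^j\nabla_z^kf|\le C_{jk}\Big(\frac{1+\zeta}{r}\Big)^{j+k}\quad(j+k\ge1),
\qquad |r\partial_rf|\le C(1+\zeta)^2,\label{G2}\\
f=\frac{d(x,z)^2}{2r^2}+\log(2\pi r^2)+\alpha(r^2,x,z)\qquad\text{for }d(x,z)\le2d_0.\label{G3}
\end{gather}
Here $2d_0$ is less than the injectivity radius, $\alpha$ is smooth up to $r=0$, and $\alpha(0,z,z)=0$. For \eqref{G1} see \cite{LY}, for \eqref{G3} see \cite{Lu}, and for \eqref{G2} with derivatives in one variable see \cite{ST}. The mixed bounds follow from \eqref{G3} when $d\le2d_0$. When $d>2d_0$ they follow from $|\nabla_x^j\nabla_z^kG_r|\le Cr^{-2(j+k)}G_r$, which is obtained by differentiating the semigroup identity. The bound on $r\partial_rf$ follows from the heat equation.

We fix a smooth cutoff $\chi$ equal to $1$ on $[0,d_0]$ and supported in $[0,2d_0)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The $L^2$ distance: previous results}

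In a cube of dimension at least three, $\dist$ is bounded by a power of the $L^2$ distance between the maps \cite{Sh85,Sh94}. Moreover, the generalized flows of Brenier \cite{Br} between smooth configurations can be approximated by smooth flows with the same endpoints and almost the same action \cite{Sh94}. Both statements fail on surfaces; see \cite{AF} for a discussion. There the diameter is infinite \cite{ER,BMS}. The two distances remain comparable on small $H^s$ neighbourhoods in the case of flat tori, as shown by Drivas, Heslin and Misio\l ek \cite{DHM}. Schiffer and Zizza \cite{SZ} recover the three-dimensional inequality on the square for rough flows on which no braiding condition is imposed.

Braids have long been used to bound the distance from below. This began with the relative rotation numbers in \cite{Sh94,GL}. Brandenbursky, Marcinkowski and Shelukhin \cite{BMS} proved on every compact oriented surface that the length of a path controls the average word length of its $N$-strand braids. We need an estimate in the opposite direction.

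The idea of prescribing the braids of almost all finite sets of trajectories is Shnirelman's \cite{Sh00}; see also \cite{KMS}. He proposed it as a relaxation of the least action problem, and announced in \cite{Sh04} that the minimizers have a velocity field. We do not use that announcement. Theorem \ref{thm:nogap} shows that any minimizer which has a velocity field realizes the distance \eqref{dist}.

Several of our tools are borrowed. Transport along the heat flow is a case of Moser's method \cite{Mo}, developed by Kim and Milman \cite{KM}. The Hessian bound \eqref{S} is a form of Hamilton's matrix Harnack inequality \cite{Ha}. Heat regularization of random point sets was used for the matching problem by Ambrosio, Stra and Trevisan \cite{AST}. The Appendix uses dyadic flatness coefficients in the spirit of Jones \cite{Jo}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From braids to diffeomorphisms: the construction}\label{sec:construction}

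\subsection{The heat flow map}

For a probability measure $\nu$ on $M$ put
$$
\rho_r(x)=\int G_r(x,z)\,d\nu(z),\qquad b_r=-r^2\nabla\log\rho_r,\qquad S_r=\nabla b_r .
$$
The heat equation reads $r\partial_r\rho+\diver(\rho b)=0$. Hence the solutions of
$$
r\,\frac{dX_r}{dr}=b_r(X_r)
$$
carry $\rho_r\mu$ to $\rho_s\mu$. For $r\ge1$ the density $\rho_r$ is bounded below and tends to $1$ in every $C^k$ at a rate $e^{-cr^2}$, uniformly in $\nu$. So $X_r\mapsto X_\infty$ is a diffeomorphism taking $\rho_r\mu$ to $\mu$. We denote its differential by $\Phi_r$. A quantity evaluated at $X_r$ will be regarded as a function of $X_\infty$, so that its norm $\|\cdot\|$ is its norm in $L^2(\rho_r\mu)$.

If $\nu$ has a smooth positive density, we can start at $r=0$. This gives a diffeomorphism $T_\nu$ which takes $\nu$ to $\mu$ and depends smoothly on $\nu$.

For a function $F(x,z)$ write $\av{F}=\rho_r(x)^{-1}\int F\,G_r\,d\nu(z)$. Let $\Cov$ and $\Var$ denote the covariance and variance for this average. With $\nabla=\nabla_x$ we have
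\begin{equation}\label{post}
\begin{gathered}
\nabla\av{F}=\av{\nabla F}-\Cov(F,\nabla f),\\
b=r^2\av{\nabla f},\qquad S=r^2\av{\nabla^2f}-r^2\Cov(\nabla f,\nabla f).
\end{gathered}
\end{equation}

Choose $\delta_0\le d_0/3$ so that $\nabla^2(d^2/2)\le1.01$ for $d\le3\delta_0$, and put $c_0=\frac13\min_x\mu(B(x,\delta_0/8))$. Call $\nu$ \emph{spread} if every open ball of radius $\delta_0$ has mass greater than $c_0$. This condition is open for weak convergence. If it holds, then by \eqref{G1} the points with $d(x,z)\ge3\delta_0$ have weight at most $Ce^{-\delta_0^2/r^2}$ in the average $\av{\cdot}$. Dropping the covariance in \eqref{post} and using \eqref{G2} and \eqref{G3}, we obtain
\begin{equation}\label{S}
S_r\le1.01+Cr^2,\qquad\text{and hence}\qquad
\Big|\frac{\partial X_s}{\partial X_r}\Big|\le C\Big(\frac sr\Big)^{1.01}\quad(0<r\le s\le1).
\end{equation}

\subsection{Moving the measure}

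Give each point $z$ of the support of $\nu$ a velocity $w(z)$ and an angular velocity $\omega(z)$. The resulting variations of $\rho$ and $b$ are
$$
\dot\rho_r=\int w\cdot\nabla_zG_r\,d\nu,\qquad \dot b_r=-r^2\nabla(\dot\rho_r/\rho_r).
$$
Let $P_{z\to x}$ be parallel transport along the shortest geodesic, and put
\begin{gather*}
A_z(x)=\chi(d(x,z))\,P_{z\to x}\big(w(z)+\omega(z)J\exp_z^{-1}x\big),\\
W=\av{A},\qquad E=\dot b+SW-r\partial_rW-\nabla_bW .
\end{gather*}
Along a trajectory, $r\,\frac{d}{dr}(\Phi_rW_r)=\Phi_r(\dot b_r-E_r)$. Therefore the vector field
\begin{equation}\label{U}
\U(\nu;w,\omega)=\Phi_\tau W_\tau+\int_0^\tau\Phi_rE_r\,\frac{dr}r+\int_\tau^\infty\Phi_r\dot b_r\,\frac{dr}r
\end{equation}
does not depend on $\tau\in(0,1]$. Convergence at $r=0$ for the atomic measures we use is checked in Proposition \ref{prop:thick}.

Suppose that $\nu$ is smooth and positive, and let $g_t$ be the flow of a smooth field $V_t$. Letting $\tau\to0$ in \eqref{U} gives $\Phi_0V+\int_0^\infty\Phi_r\dot b_r\,dr/r$. By variation of constants,
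\begin{equation}\label{velocity}
\text{the Eulerian velocity of }t\mapsto T_{(g_t)_*\nu}\circ g_t\text{ is }\ \U\big((g_t)_*\nu;V_t,\tfrac12\curl V_t\big).
\end{equation}

The advantage of \eqref{U} is that $E$ sees essentially only relative velocities.

\begin{lemma}\label{lem:E}
For $0<r\le1$ we have $|\dot b|^2\le C\av{(1+\zeta)^4}\av{|w|^2}$ and
$$
|E|^2\le C\av{(1+\zeta)^{10}}\Big(\Var A+r^2\Var\omega+r^4\av{|w|^2+\omega^2}\Big).
$$
\end{lemma}

\begin{proof}
Put $\dot f=w\cdot\nabla_zf$. Then $\dot b=r^2\av{\nabla\dot f}-r^2\Cov(\nabla f,\dot f)$, and the first bound follows from \eqref{G2}.

Let $\varphi=\dot f+A\cdot\nabla f$. For $d\le d_0$ the term $d^2/2r^2$ in \eqref{G3} contributes nothing to $\varphi$, by the first variation formula. What is left is a smooth function vanishing at $r=0$, $x=z$. For $d>d_0$ we use \eqref{G2} and $1/r\le\zeta/d_0$. In both cases
$$
|\varphi|+r|\nabla\varphi|\le Cr(1+\zeta)^4(|w|+|\omega|),\qquad
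|\nabla A-\omega J|\le Cr\zeta(|w|+|\omega|).
$$
Substituting $\dot f=\varphi-A\cdot\nabla f$ and using \eqref{post}, we find
\begin{align*}
E={}&-r^2\av{\nabla^2f\,(A-W)}+r^2\Cov\big(\nabla f,\nabla f\cdot(A-W)\big)
+\Cov(A,\,r\partial_rf+b\cdot\nabla f)\\
&-r^2\av{(\nabla A)^T\nabla f}-\av{\nabla_bA}\\
&+r^2\av{\nabla\varphi}-r^2\Cov(\nabla f,\varphi).
\end{align*}
The first line is at most $C\av{(1+\zeta)^4}^{1/2}(\Var A)^{1/2}$. If $\nabla A$ is replaced by $\omega J$, the second line becomes $r^2\Cov(\omega,J\nabla f)$. The error in this replacement and the third line are at most $Cr^2\av{(1+\zeta)^{10}}^{1/2}\av{|w|^2+\omega^2}^{1/2}$.
\end{proof}

\subsection{Inflating a braid}

We identify $y\in\Conf_N$ with the measure $\frac1N\sum\delta_{y_i}$ and write
$$
h=N^{-1/2},\qquad d_{ij}=d(y_i,y_j).
$$
Choose divergence-free fields $V(y;w,\omega)$, smooth in $y$ and linear in $(w,\omega)$, with $V(y_i)=w_i$ and $\nabla V(y_i)=\omega_iJ$. They are obtained by cutting off quadratic stream functions in normal coordinates.

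Let $y(t)$ be an $H^1$ path in $\Conf_N$ and let $g_t$ be the flow of $V(y;\dot y,0)$. Let $k_i^\eps$ be smooth probability densities supported in $B(y_i(0),\eps)$, with $C^3$ norms $O(\eps^{-5})$, chosen as functions of $y(0)$ and $\eps$ only. Put
\begin{equation}\label{psi}
\nu^\eps=\Big(\eps+\frac{1-\eps}N\sum_ik_i^\eps\Big)\mu,\qquad
\psi_t^\eps[y]=T_{(g_t)_*\nu^\eps}\circ g_t\circ T_{\nu^\eps}^{-1}.
\end{equation}
This is a path of area-preserving diffeomorphisms starting at the identity, and we regard it as a path in $\D$. Finally, set
$$
\cT(y)=\int_0^1\frac1N\sum_{i\ne j}|\dot y_i|^2\Big(\frac h{d_{ij}}\Big)^2dt .
$$

\begin{proposition}\label{prop:thick}
Let $N\ge3$ and let $y,y'$ be $H^1$ paths of spread configurations.
\begin{enumerate}
\item As $\eps\to0$, the velocity of $\psi_t^\eps[y]$ converges to $\U(y;\dot y,0)$ in $L^2([0,1]\times M)$.
\item If $y$ and $y'$ are homotopic in $\Conf_N$ with fixed endpoints, then
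$$
\limsup_{\eps\to0}\dist\big(\psi_1^\eps[y],\psi_1^\eps[y']\big)\le\|\U(y(1);0,\Theta)\|
$$
for some $\Theta\in\R^N$ with $\frac1N\sum\Theta_i^2\le C(\cT(y)+\cT(y'))$, where $C$ depends only on $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let a diffeomorphism $g\in\Diffmu(M)$ and a smooth field $V$ range over a compact family for which $\bar y=g(y(0))$ is spread and the symmetric part $\Sigma$ of $\nabla V$ vanishes at each $\bar y_i$. Put $\omega=\frac12\curl V$. We claim that
\begin{equation}\label{limit}
\U(g_*\nu^\eps;V,\omega)\to\U(\bar y;V,\omega)\quad\text{in }L^2,\text{ uniformly.}
\end{equation}
In proving this, constants may depend on $N$ and on the family, and $\eps=0$ stands for the atomic measure.

Taylor's formula gives $|A_z(x)-V(x)|\le C(d\,|\Sigma(z)|+d^2)$ and $|\omega(z)-\omega(x)|\le Cd$, where $d=d(x,z)$. Also $\int|\Sigma|^4\,d(g_*\nu^\eps)\le C\eps$. By \eqref{G1}, all moments of $\zeta$ under $G_r(\cdot,z)\mu$ are bounded. Lemma \ref{lem:E} and the Cauchy--Schwarz inequality therefore give
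$$
\|E_r\|\le C(\eps^{1/4}r+r^2).
$$
For $\eps>0$ the bounds on the density give $|S_r|\le Cr^2\eps^{-12}$. Together with \eqref{S} this shows that $|\Phi_r|\le C\max(r,\eps^6)^{-1.01}$. So the middle term of \eqref{U} has norm at most $C(\eps^{0.19}+\tau^{0.99})$, also for $\eps=0$. For fixed $\tau$ the other two terms converge uniformly, because they depend on the measure only through integrals of smooth kernels. This proves \eqref{limit}. Part (1) follows from \eqref{velocity} and linearity in $\dot y$.

For (2), choose a homotopy $y^s$ from $y$ to $y'$ which is smooth in $s$ with values in $H^1$. Parallel transport along $y_i^s$ differs from parallel transport along $y_i$ by a rotation through an angle $\Theta_i(s)$. Up to sign, this is the integral of the curvature form over the surface swept out by the $i$-th strand. Put $\Theta_i=\Theta_i(1)$ and $\omega_i^s=s\Theta_i-\Theta_i(s)$, and let $g_t^s$ be the flow of $V(y^s;\dot y^s,\omega^s)$. Note that $\omega^0=\omega^1=0$.

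The map $g_1^s$ sends $y(0)$ to $y(1)$. Its differential at $y_i(0)$ is that of $g_1^0$ followed by rotation through $s\Theta_i$. Hence the field generating $s\mapsto g_1^s$ vanishes at $y_i(1)$ and has derivative $\Theta_iJ$ there. Substituting $g_t^s$ in \eqref{psi} and setting $t=1$ gives a path in $\D$ from $\psi_1^\eps[y]$ to $\psi_1^\eps[y']$. By \eqref{velocity} and \eqref{limit}, its length tends to $\|\U(y(1);0,\Theta)\|$.

It remains to bound $\Theta$. On the torus the curvature form is exact. In higher genus it is cohomologous to a multiple of a hyperbolic area form. In both cases it has a bounded primitive on the universal cover, so $|\Theta_i|\le C\int(|\dot y_i|+|\dot y_i'|)\,dt$, which suffices.

On the sphere, consider the sum of the two pullbacks of the curvature form to $\Conf_2$. It has a primitive bounded by $C/d$, namely a multiple of $d^c\log|x-x'|^2$, formed with the chordal distance of the round sphere, plus a smooth form. By Stokes' theorem, $|\Theta_i+\Theta_j|$ is at most $C\int(|\dot y_i|+|\dot y_j|)d_{ij}^{-1}\,dt$ plus the same term for $y'$. We conclude with the inequality $2(N-2)\sum\Theta_i^2\le\sum_{i\ne j}(\Theta_i+\Theta_j)^2$.
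\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From braids to diffeomorphisms: one configuration}\label{sec:one}

In this section $y$ is a fixed spread configuration, and constants do not depend on $y$ or $N$. We measure the irregularity of $y$ near a point $x$ by
\begin{equation}\label{K}
K(x)=1+\sum_s\Big(\frac sh\Big)^{3/4}\int_M|\rho_s(X)-1|\Big(1+\frac{d(X,x)}s\Big)^{-3}\frac{d\mu(X)}{s^2},
\end{equation}
where $s$ runs over the numbers $2^kh\le1$ with $k\ge-1$. Put $K_i=K(y_i)$.

Clearly $K(x')\le CK(x)$ if $d(x,x')\le h$. Next, write $\rho_r-1$ as the heat evolution of $\rho_s-1$, where $s\in(r/4,r/2]$. Then \eqref{G1} and \eqref{G2} give
\begin{equation}\label{K1}
\sum_{j=0}^2r^j|\nabla^j(\rho_r-1)|(X)\le CK(x)\Big(\frac hr\Big)^{3/4}\Big(1+\frac{d(X,x)}r\Big)^3\qquad(h\le r\le1).
\end{equation}
For $r\ge1$ the left side is at most $CK(x)h^{3/4}e^{-cr^2}$. Finally, the lower bound in \eqref{G1} gives
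\begin{equation}\label{K2}
\sum_j\Big(1+\frac{d_{ij}}s\Big)^{-3}\le CK_i\Big(1+\frac sh\Big)^2\qquad(0<s\le1).
\end{equation}

\begin{lemma}\label{lem:traj}
There is a constant $C_1$ with the following property. Given $0<r\le1$, a point $X$ and any index $i$, put
$$
\Lambda=K_i+\frac{d(X,y_i)}r+\log_+\frac hr,\qquad r_*=C_1\Lambda^8h .
$$
Then at the point $X$ and scale $r$:
\begin{enumerate}
\item $\av{(1+\zeta)^{10}}\le C(\Lambda+\log_+(r/h))^{10}$ and $|\Phi_r|\le C(1+r_*/r)^{1.01}$;
\item if $r\ge r_*$, then $|\rho_r-1|+r|\nabla\rho_r|\le\frac12$, and $|\Phi_rv-v|\le C(r_*/r)^{1/2}|v|$ for $v\in T_XM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow the trajectory with $X_r=X$ for $r\le s\le1$, and put $\sigma_s=d(X_s,y_i)/s$. Since $s\frac d{ds}\log\rho_s(X_s)=-\Tr S_s$, the bounds \eqref{S} and \eqref{G1} give
$$
\rho_s(X_s)\ge c\,(r/s)^3\rho_r(X)\ge c\,(r/s)(h/s)^2e^{-\sigma_r^2}.
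$$
By \eqref{G1} and \eqref{K2}, at the point $X_s$ and scale $s$,
$$
\av{e^{\zeta^2/8}}\le\frac{C(h/s)^2}{\rho_s(X_s)}\sum_je^{-d(X_s,y_j)^2/8s^2}
\le CK_i(1+\sigma_s)^3\Big(1+\frac sh\Big)^2\,\frac sr\,e^{\sigma_r^2}.
$$
Jensen's inequality now yields
$$
\av{(1+\zeta)^{10}}^{1/10}\le C\big(\Lambda+\log_+(s/h)+\log(1+\sigma_s)\big).
$$
For $s=r$ this is the first claim.

We have $s\,d\sigma_s/ds\le|b_s|/s-\sigma_s$ and $|b_s|\le Cs\av{1+\zeta}$. So $\sigma_s$ decreases whenever it exceeds a large multiple of the nondecreasing function $\Lambda+\log_+(s/h)$. It therefore stays below such a multiple. By \eqref{K1},
$$
\sum_{j=0}^2s^j|\nabla^j(\rho_s-1)|(X_s)\le C\Lambda^4(h/s)^{1/2}\qquad(\max(r,h)\le s\le1).
$$
Choose $C_1\ge1$ so that the right side is at most $\frac12(r_*/s)^{1/2}$. Then $|S_s|+|b_s|\le C(r_*/s)^{1/2}$ along the trajectory for all $s\ge\max(r,r_*)$. Integrating the linearized flow gives (2). The term $|b_s|$ accounts for the turning of the tangent plane in the ambient space. For $r<r_*$, use \eqref{S} up to the scale $\min(r_*,1)$. The rest of the flow has bounded differential, and this completes (1).
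\end{proof}

Given velocities $w_i$ at the points $y_i$, put
\begin{gather*}
H_i=K_i^{30}\Big(1+\sum_{j\ne i}\Big(\frac h{d_{ij}}\Big)^3\Big),\qquad
\cE=\frac1N\sum_iH_i|w_i|^2,\\
\cA=\frac1N\sum_{i\ne j}\min(K_i,K_j)^{30}\Big(\frac h{d_{ij}}\Big)^3|w_i-w_j|^2 .
\end{gather*}

\begin{proposition}\label{prop:one}
Let $1\le R\le1/(2h)$, and let $W$ be formed with $\omega=0$. Then
\begin{equation}\label{main}
\|\U(y;w,0)-W_{Rh}\|\le C_R(\cA+h^2\cE)^{1/2}+C(\cE/R)^{1/2}+C\int_{Rh/2}^1\|\dot\rho_r\|_{L^2(\mu)}\,dr,
\end{equation}
where only $C_R$ depends on $R$. Moreover, for any $\omega\in\R^N$,
\begin{equation}\label{rot}
\|\U(y;0,\omega)\|^2\le Ch^2\,\frac1N\sum_iH_i\omega_i^2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $G_i,\zeta_i,A_i,\Lambda_i$ for the quantities associated with $y_i$. We estimate the three terms of \eqref{U} with $\tau=Rh$.

\emph{Small scales.} For $r\le Rh$ and every $i$, Lemma \ref{lem:traj} gives
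$$
|\Phi_r|^2\av{(1+\zeta)^{10}}\le C_RK_i^{30}(1+\zeta_i)^{30}(h/r)^{5/2}.
$$
Since $N\rho_r\ge\sqrt{G_iG_j}$, we have
$$
\rho_r\Var A\le\frac1{2N}\sum_{i\ne j}\sqrt{G_iG_j}\,|A_i-A_j|^2,
$$
and here $|A_i-A_j|\le|w_i-w_j|+Cr(\zeta_i|w_i|+\zeta_j|w_j|)$. By \eqref{G1} and the inequality $\zeta_i+\zeta_j\ge d_{ij}/r$,
$$
\int_M\sqrt{G_iG_j}\,(1+\zeta_i+\zeta_j)^{32}\,d\mu\le C(r/d_{ij})^3 .
$$
Lemma \ref{lem:E} now gives $\|\Phi_rE_r\|^2\le C_R(r/h)^{1/2}(\cA+h^2\cE)$. Taking the square root and integrating against $dr/r$ yields the first term of \eqref{main}.\emph{The scale $Rh$.} Treating the cases $Rh\ge r_*$ and $Rh<r_*$ separately, we get $|\Phi W-W|\le C\Lambda_i^9R^{-1/2}|W|$ for every $i$. Since $\rho|W|^2\le\frac1N\sum G_i|w_i|^2$, it follows that $\|\Phi W-W\|^2\le C\cE/R$.

\emph{Large scales.} Let $Rh\le r\le1$. Call $X$ regular if $r\ge r_*$ for at least one index $i$. At regular points $\rho_r$ is comparable to $1$, and
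$$
|\Phi_r\dot b_r|\le C(r|\dot\rho_r|+r^2|\nabla\dot\rho_r|).
$$
As $\dot\rho$ solves the heat equation, these points contribute at most $Cr\|\dot\rho_{r/2}\|_{L^2(\mu)}$ to $\|\Phi_r\dot b_r\|$.

At the other points $r<r_*$ for every $i$, and so $|\Phi_r|^2\av{(1+\zeta)^4}\le C\Lambda_i^{21}(h/r)^2$ for every $i$. By Lemma \ref{lem:E} they contribute at most $C(h/r)\cE^{1/2}$. Finally, for $r\ge1$ we have $\|\Phi_r\dot b_r\|\le Ce^{-cr^2}\|\dot\rho_{1/2}\|_{L^2(\mu)}$. Integrating against $dr/r$, and recalling that $\|\dot\rho_r\|_{L^2(\mu)}$ is nonincreasing, proves \eqref{main}.

For \eqref{rot} take $\tau=h$. Now $\dot b=0$ and $|A_i|\le r\zeta_i|\omega_i|$, so that $\rho|W_h|^2\le\frac{h^2}N\sum G_i\zeta_i^2\omega_i^2$. For $r\le h$,
$$
|A_i-A_j|+r|\omega_i-\omega_j|\le h(1+\zeta_i)|\omega_i|+h(1+\zeta_j)|\omega_j| .
$$
The small-scale argument and Lemma \ref{lem:traj}(1) then give \eqref{rot}.
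\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From braids to diffeomorphisms: random configurations}\label{sec:random}

Fix a motion $\eta$ with velocity field $u$. Choose labels $a_1,\dots,a_N$ independently with law $\mu$, and put $x_i(t)=\eta_t(a_i)$ and $v_i=\dot x_i$. At each time the points $x_i(t)$ are independent with law $\mu$. We write $\Et=\EE\int_0^1dt$. Constants may now depend on $\eta$, but not on $N$, which is taken large.

\subsection{Close encounters}

The construction cannot be applied to $x(t)$ directly. Two particles passing at a distance $d\ll h$ make their parcels turn about each other at $h/d$ times their relative speed, and $d^{-2}$ is not integrable in the plane. We must first move such pairs apart and slow down their rotation.

When $d(x_i,x_j)<2d_0$, let $m$ be the geodesic midpoint of the pair, and let $n\in T_mM$ be the unit vector pointing to $x_i$. The accumulated angle of the pair is
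$$
\theta_{ij}(t)=\int_0^t\chi(d(x_i,x_j))\,\frac{Dn}{dt}\cdot Jn\,dt .
$$
It is symmetric in $i$ and $j$. Its derivative need not be square-integrable on average, but a bounded correction repairs this.

\begin{lemma}\label{lem:winding}
There is an $H^1$ function $\vartheta_{ij}=\vartheta_{ji}$, depending measurably on the two paths $x_i,x_j$ alone, such that $|\vartheta_{ij}-\theta_{ij}|\le C$, $\vartheta_{ij}=\theta_{ij}$ at $t=0,1$, and $\Et\,\dot\vartheta_{ij}^2<\infty$.
\end{lemma}

The proof is in Appendix \ref{app}. For a pair with $d(x_i,x_j)<h$ put
$$
D=\min\Big(h,\ \min_{k\ne i,j}d(x_k,m)\Big),\qquad\lambda=\frac{10\,d(x_i,x_j)}D,
$$
and call the pair \emph{tight} if $\lambda<1$. Members of a tight pair are each other's unique nearest neighbours, so tight pairs are disjoint. Replace each tight pair by
$$
y_i,\,y_j=\exp_m\Big(\pm\frac D{20}\,e^{(1-\lambda)(\vartheta_{ij}-\theta_{ij})J}\,n\Big),
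$$
and put $y_k=x_k$ for the other particles. The two definitions agree at $\lambda=1$, so $y$ is an $H^1$ path. We call it the \emph{separated sample} of $\eta$. Write $w_i=\dot y_i$ and $p_i=w_i-v_i$. Let $\ell_i$ be the minimum of $h$ and the distance from $x_i$ to its second nearest neighbour.

\begin{lemma}\label{lem:sep}
If two samples are homotopic with fixed endpoints, then so are the separated samples. Moreover, $d(x_i,y_i)\le h/10$, and for all $j\ne i$ and almost all $t$,
\begin{gather}
d_{ij}\ge c\max\big(\ell_i,d(x_i,x_j)\big),\label{sep1}\\
|p_i|^2\le Ch^2|v_i|^2+C\sum_{k\ne i:\ d(x_i,x_k)\le2\ell_i}\big(|v_i-v_k|^2+\ell_i^2\dot\vartheta_{ik}^2\big).\label{sep2}
\end{gather}
For a tight pair, $|p_i+p_j|\le Ch(|v_i|+|v_j|+|w_i|+|w_j|)$.
\end{lemma}

\begin{proof}
For a tight pair $|\ell_i-D|\le D/20$. The particle $i$ is moved by at most $D/10$, which is at most one ninth of its distance to any third particle. The same holds while radius and angle are interpolated linearly between their old and new values. This interpolation is therefore a homotopy in $\Conf_N$. At $t=0,1$ it depends only on $x(t)$, and the first claim follows.

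If $i,j$ form a tight pair, then $d_{ij}=D/10$. If they do not, then $d_{ij}\ge\frac79d(x_i,x_j)$ and $\ell_i\le11\,d(x_i,x_j)$. This gives \eqref{sep1}.

Now consider a tight pair. In the ambient space, $\dot m$ and the derivative of $\exp_m^{-1}x_i$ are $\frac12(v_i+v_j)$ and $\frac12(v_i-v_j)$, up to errors $O(h)(|v_i|+|v_j|)$. The same holds for $y_i,y_j$ with $w$ in place of $v$. The midpoints coincide, which gives the last claim. We also get
$$
D\lambda|\dot\theta_{ij}|+D|\dot\lambda|+|\dot D|\le C\big(|v_i-v_j|+|v_i-v_k|+h|v_i|\big).
$$
Here $k$ is a third particle realizing the minimum in $D$, and its term is omitted if $D=h$. The covariant derivative of $\exp_m^{-1}y_i$ has length at most
$$
|\dot D|+D\,\big|\lambda\dot\theta_{ij}+(1-\lambda)\dot\vartheta_{ij}-\dot\lambda(\vartheta_{ij}-\theta_{ij})\big| .
$$
Since $|\vartheta_{ij}-\theta_{ij}|\le C$, this proves \eqref{sep2}.
\end{proof}

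\subsection{Averaged estimates}

The quantities of Section \ref{sec:one} now refer to $y(t)$ and $w(t)$.

\begin{lemma}\label{lem:avg}
With probability tending to $1$ as $N\to\infty$, the configuration $y(t)$ is spread for all $t$. At each time $\EE H_1^{5/4}\le C$, and all moments of $K_1$ are bounded. Furthermore,
$$
\Et\,\cA\to0,\qquad\Et\,H_1|p_1|^2\to0,\qquad\Et\,\cE\le C,
$$
and $\Et\,\|\dot\rho_r\|_{L^2(\mu)}^2\le Ch^2r^{-4}$ for $h/2\le r\le1$.
\end{lemma}

\begin{proof}
Discard a set of labels of measure less than $c_0$ so that the remaining trajectories have bounded energy. Choose a finite set of times between which these trajectories move less than $\delta_0/8$, and a finite $\delta_0/8$-net in $M$. Apply the law of large numbers, at these times, to the balls of radius $\delta_0/8$ about the points of the net. This proves the first claim.

Let $\rho^x$ and $\dot\rho^x$ be formed with $(x,v)$ in place of $(y,w)$. For $h/2\le s\le1$, the difference $\rho^x_s(X)-1$ is a sum of independent centred terms. They are bounded by $C(h/s)^2$ and have total variance at most $C(h/s)^2$. By Bernstein's inequality, the sum has norm at most $C_qh/s$ in every $L^q$ of the sample space. This remains true if we condition on one or two of the paths. Also $|\rho_s-\rho_s^x|\le C(h/s)\rho_{3s}^x$, by \eqref{G1} and \eqref{G2}. Minkowski's inequality in \eqref{K} shows that all moments of $K_1$ are bounded, also conditionally on $x_1$ or on $x_1,x_2$.

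By \eqref{sep1} and \eqref{K2} we have $H_1\le CK_1^{31}(h/\ell_1)^3$. The probability that $\ell_1<sh$ is at most $Cs^4$ given $x_1$, and at most $Cs^2$ given $x_1$ and $x_2$. H\"older's inequality therefore gives
\begin{equation}\label{cond}
\EE\big[H_1^{5/4}\,\big|\,x_1\big]\le C,\qquad
\EE\big[K_1^{31}(h/\ell_1)^{3/2}\,\big|\,x_1,x_2\big]\le C .
\end{equation}

In $\cA$ we use $|w_i-w_j|\le|v_i-v_j|+|p_i|+|p_j|$ and \eqref{sep1}. To the terms $p_i$ we apply \eqref{sep2}. When $d=d(x_1,x_2)\le2h$, we bound $\max(\ell_1,d)^{-3}$ by $\ell_1^{-3/2}d^{-3/2}$. With $k(s)=\min(s^{-3/2},s^{-3})$ and $N=h^{-2}$, the estimates \eqref{cond} give
\begin{align*}
\Et\big(\cA+H_1|p_1|^2\big)\le{}&C\int_0^1\!\!\iint h^{-2}k\Big(\frac{d(z,z')}h\Big)|u_t(z)-u_t(z')|^2\,d\mu(z)\,d\mu(z')\,dt\\
&+C\,\Et\big[\dot\vartheta_{12}^2\,\mathbf 1_{\{d(x_1,x_2)\le2h\}}\big]+Ch^2 .
\end{align*}
The function $k(|\cdot|)$ is integrable on $\R^2$. So the first term is bounded by a multiple of $\int\|u_t\|^2dt$, and it tends to zero for continuous $u$. Hence it tends to zero for every $u\in L^2$. The second term tends to zero by Lemma \ref{lem:winding} and dominated convergence. Together with \eqref{cond} this also bounds $\Et\,\cE$.

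Next, $\dot\rho_r^x(X)=\frac1N\sum\frac d{dt}G_r(X,x_i)$ is a sum of independent terms. They are centred for almost every $t$, because the law of $x_i(t)$ does not depend on $t$. Hence
$$
\Et\,\|\dot\rho_r^x\|_{L^2(\mu)}^2\le Ch^2r^{-4}.
$$
The difference $\dot\rho-\dot\rho^x$ is a sum over tight pairs. In each pair, replace $\nabla_zG_r$ by its value at the midpoint and use the last claim of Lemma \ref{lem:sep}. This gives
$$
|\dot\rho_r-\dot\rho_r^x|(X)\le\frac{Ch}{r^2}\,\frac1N\sum_i(|v_i|+|w_i|)\,G_{3r}(X,y_i).
$$
By \eqref{K1}, $\int\rho_{3r}\,G_{3r}(\cdot,y_i)\,d\mu=\rho_{3\sqrt2r}(y_i)\le CK_i$. By the Cauchy--Schwarz inequality, the squared $L^2(\mu)$ norm of the difference is therefore at most $Ch^2r^{-4}\frac1N\sum K_i(|v_i|^2+|w_i|^2)$. This completes the proof.
\end{proof}

\begin{theorem}\label{thm:sample}
Let $y$ be the separated sample of a motion $\eta$ with velocity field $u$. Let $u^\eps$ be the velocity of $\psi_t^\eps[y]$. As $N\to\infty$,
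$$
\lim_{\eps\to0}\int_0^1\|u_t^\eps-u_t\|^2\,dt\ \longrightarrow\ 0\quad\text{in probability.}
$$
If $\eta'\sim\eta$ and $y'$ is the separated sample of $\eta'$ with the same labels, then
$$
\limsup_{\eps\to0}\dist\big(\psi_1^\eps[y],\psi_1^\eps[y']\big)\ \longrightarrow\ 0\quad\text{in probability.}
$$
\end{theorem}

\begin{proof}
We work on the event that the samples are spread at all times, and restrict expectations to this event. Fix $R$. By \eqref{main} and Lemma \ref{lem:avg},
$$
\limsup_{N\to\infty}\Et\,\|\U(y;w,0)-W_{Rh}\|^2\le C/R .
$$
Let $\tilde u$ be a smooth time-dependent vector field. From the definition of $W$,
$$
\|W_{Rh}-\tilde u\|^2\le\frac2N\sum_i|w_i-\tilde u(y_i)|^2
+C_{\tilde u}\Big(R^2h^2(1+\cE)+\|d(X_{Rh},X_\infty)\|^2\Big).
$$
We have $\|d(X_{Rh},X_\infty)\|\le\int_0^\infty\|b_s\|\,ds/s$, where $b_s$ is evaluated at $X_s$. The integrand is at most $Ce^{-cs^2}$, by \eqref{post} and \eqref{G2} for $s\le1$ and by the decay of $\rho_s-1$ for $s\ge1$. For each fixed $s$ it tends to zero in mean square, by \eqref{K1}. So this term is negligible. Since $\Et|p_1|^2\to0$ and $v_1=u(x_1)$, we obtain
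$$
\limsup_{N\to\infty}\Et\,\|W_{Rh}-\tilde u\|^2\le2\int_0^1\|u_t-\tilde u_t\|^2\,dt .
$$
Letting $\tilde u\to u$ and $R\to\infty$ gives $\Et\,\|\U(y;w,0)-u\|^2\to0$. The first claim now follows from Proposition \ref{prop:thick}(1).

By Lemma \ref{lem:sep}, the paths $y$ and $y'$ are almost surely homotopic. By \eqref{K2} we have $\sum_{j\ne i}(h/d_{ij})^2\le CH_i\log N$, so $\cT(y)$ and $\cT(y')$ have expectation $O(\log N)$. Proposition \ref{prop:thick}(2) and \eqref{rot} bound the square of the upper limit in question by
$$
\frac CN\,\max_iH_i\,\big(\cT(y)+\cT(y')\big),
$$
with $H_i$ taken at time $1$. Since $\EE\max_iH_i^{5/4}\le CN$, this is $O(N^{-1/5}\log N)$ in probability.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The completion}

We need one elementary observation. Let $\phi_t$ and $\psi_t$ be paths in $\D$ starting at $e$, with velocities $u$ and $\tilde u$, and suppose that $\phi_t$ is smooth. The path $t\mapsto\phi_T\phi_t^{-1}\psi_t$ joins $\phi_T$ to $\psi_T$, and therefore
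\begin{equation}\label{stab}
\dist(\phi_T,\psi_T)\le C_\phi\int_0^T\|u_t-\tilde u_t\|\,dt .
\end{equation}

\begin{theorem}\label{thm:nogap}
Let $\phi\in\D$ be represented by a smooth path $\phi_t$. If a motion $\eta$ has the same braid as $\phi_t\circ\eta_0$, then
$$
\dist(e,\phi)\le L(\eta).
$$
\end{theorem}

\begin{proof}
Let $y$ and $y'$ be the separated samples of $\eta$ and of $\phi_t\circ\eta_0$, and let $\delta>0$. By Theorem \ref{thm:sample} and \eqref{stab}, we can choose first $N$, then a sample, and then $\eps$, so that
$$
\dist(e,\psi_1^\eps[y])\le L(\eta)+\delta,\qquad
\dist(\psi_1^\eps[y],\psi_1^\eps[y'])\le\delta,\qquad
\dist(\psi_1^\eps[y'],\phi)\le\delta .
$$
Add these inequalities and let $\delta\to0$.
\end{proof}

We can now describe the completion.

\begin{theorem}\label{thm:completion}
Let $M$ be a closed connected oriented Riemannian surface. The map $\phi\mapsto[\phi]$ extends to an isometric embedding of the metric completion of $(\D,\dist)$ in $(\Br(M),\dist_{\Br})$. For $[\eta]\in\Br(M)$ the following are equivalent:
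\begin{enumerate}
\item[(a)] $[\eta]$ belongs to the completion;
\item[(b)] $[\eta]$ is the braid of a motion which, for $0\le t<1$, is a smooth path of area-preserving diffeomorphisms;
\item[(c)] the diffeomorphisms \eqref{psi}, built from the separated sample $y$ of $N$ random particles of $\eta$, satisfy
$$
\limsup_{\eps\to0}\dist_{\Br}\big([\psi_1^\eps[y]],[\eta]\big)\to0\quad\text{in probability as }N\to\infty .
$$
\end{enumerate}
In particular, two motions as in \textup{(b)} converge to the same point of the completion as $t\to1$ if and only if they have the same braid.
\end{theorem}

\begin{proof}
Clearly $\dist_{\Br}([\phi],[\phi'])\le\dist(\phi,\phi')$. Conversely, let $\xi$ be a competitor in \eqref{distBr}, and let the path $\gamma_t$ represent $\phi'\phi^{-1}$. The path $\phi_t$ followed by $\gamma_t\circ\phi$ represents $\phi'$. Hence $\xi$ has the same braid as $\gamma_t\circ\xi_0$. By right invariance and Theorem \ref{thm:nogap}, $\dist(\phi,\phi')\le L(\xi)$. So the map is isometric on $\D$.

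Given a Cauchy sequence in $\D$, pass to a subsequence whose successive terms are joined by smooth paths of length $O(4^{-k})$. Start at $e$, and traverse the $k$-th path in time $2^{-k}$, with bounded speed and at rest near its ends. We obtain a smooth path on $[0,1)$ with finite energy. Almost every trajectory extends to $t=1$, and this gives a motion as in (b).

For any motion as in (b), the part after time $t$ has length tending to zero as $t\to1$. So its configurations at time $t$ form a Cauchy family in $\D$ and converge to its braid in $\Br(M)$. Thus the completion is identified with the closure of $\D$ in $\Br(M)$, and (a) is equivalent to (b).

It is clear that (c) implies (a). Assume (a) and let $\delta>0$. Then $\eta\sim\eta'=\phi*\xi$, where $\phi$ is a smooth path occupying the time interval $[0,\frac12]$ and $L(\xi)<\delta$. Apply Theorem \ref{thm:sample} and \eqref{stab} to the separated sample $y'$ of $\eta'$. Up to errors that tend to zero in probability, $\psi_{1/2}^\eps[y']$ is the endpoint of $\phi$, the rest of this path has length $L(\xi)$, and $\psi_1^\eps[y']$ coincides with $\psi_1^\eps[y]$. So the upper limit in (c) is at most $2\delta+o(1)$.
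\end{proof}

\begin{remark}\label{rem:cover}
By \cite{Mo,EE}, the fundamental group of the identity component of $\Diffmu(M)$ is trivial in genus at least two. There $\D$ is the identity component itself. For the sphere the fundamental group is $\Z_2$, and for the torus it is $\Z^2$. It acts on $\D$ and on its completion by isometries with closed orbits. The completion of the identity component is the quotient by this action.
\end{remark}

The following consequence can be stated without reference to braids.

\begin{corollary}\label{cor:homeo}
Let $\eta_t$ be a continuous path of area-preserving homeomorphisms of $M$ from the identity to a diffeomorphism $\phi$. Suppose that almost every trajectory is absolutely continuous and that $\int_0^1\|\dot\eta_t\|^2dt<\infty$. Then for every $\delta>0$ there is a smooth path in $\Diffmu(M)$ from the identity to $\phi$ of length at most $\int_0^1\|\dot\eta_t\|\,dt+\delta$.
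\end{corollary}

\begin{proof}
The path is a motion, with $u_t=\dot\eta_t\circ\eta_t^{-1}$. The inclusion of $\Diffmu(M)$ in the group of orientation-preserving homeomorphisms is a weak homotopy equivalence \cite{Mo,EE,Hm}. So $\eta$ is homotopic, with fixed endpoints, to a smooth path in $\Diffmu(M)$, and it has the same braid as that path. Apply Theorem \ref{thm:nogap}.
\end{proof}

In Shnirelman's three-dimensional theorem, one particle at a time is enough to distinguish points of the completion. On a surface no fixed number is enough.

\begin{example}\label{ex:brunnian}
Fix $N$ and put $m=2N+1$. In an area-preserving chart, take round discs $B_1,\dots,B_m$ in a row, such that consecutive discs overlap and the others are disjoint. Let $\tau_k$ be the motion which rotates $B_k$ rigidly through $2\pi$ and leaves the rest of the fluid at rest.

Smoothing the angle of rotation across an annulus of width $\delta$ changes the braid by $O(\sqrt\delta)$ in $\dist_{\Br}$. Following a motion by a smooth isotopy is a Lipschitz map of $\Br(M)$ which preserves $\D$. Hence every word in the $\tau_k^{\pm1}$ belongs to the completion. Consider
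$$
c=[\cdots[[\tau_1,\tau_2],\tau_3],\cdots,\tau_m].
$$
Any $N$ particles miss one of the discs, so their braid under $c$ is trivial.

Now place one particle near the axis of the row in each of the $m+1$ regions $B_1\setminus B_2$, $B_k\cap B_{k+1}$ and $B_m\setminus B_{m-1}$. On these particles $\tau_k$ acts as the square of the $k$-th Artin generator. By \cite{CP}, the only relations among these squares are that nonconsecutive ones commute. So they may be sent to the elementary matrices $I+E_{k,k+1}$, and $c$ is then sent to $I+E_{1,m+1}\ne I$. After we add two particles outside the chart, the braid remains nontrivial in $M$ \cite[Theorem 3.18]{FM}. Such configurations have positive measure, so $c$ is at positive distance from the identity.
\end{example}

\begin{remark}
We do not claim that every element of $\Br(M)$ satisfies the conditions of Theorem \ref{thm:completion}. Surfaces with boundary and generalized flows without a velocity field are not treated here.
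\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The winding of two particles}\label{app}

Let $z:[0,1]\to\R^2$ be continuous. For a dyadic interval $Q=[a,b]$ with midpoint $c$, put
$$
\beta_Q(z)=\big|z(c)-\tfrac12(z(a)+z(b))\big| .
$$
The numbers $2\beta_Q|Q|^{-1/2}$ are the moduli of the Haar coefficients of $\dot z$, so
\begin{equation}\label{haar}
\sum_Q\frac{\beta_Q(z)^2}{|Q|}\le\frac14\int_0^1|\dot z|^2dt .
\end{equation}
If $z$ does not vanish, put
$$
s_Q=\min\Big(1,\frac{\beta_Q(z)}{|z(c)|}\Big),\qquad \mathcal N(z)=\sum_Q\frac{s_Q^3}{|Q|}.
$$

\begin{lemma}\label{lem:planar}
Let $\mathcal I$ be a family of intervals with disjoint interiors, on each of which $\arg z$ oscillates by more than $12\pi$. Then $\sum_{I\in\mathcal I}|I|^{-1}\le4\cdot10^6\,\mathcal N(z)$.
\end{lemma}

\begin{proof}
Suppose that a dyadic interval $Q$ satisfies
\begin{equation}\label{flat}
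s_{Q'}\le10^{-2}(|Q'|/|Q|)^{1/3}\quad\text{for all dyadic }Q'\subset Q .
\end{equation}
We claim that $\arg z$ oscillates by at most $4\pi$ on $Q$.

Let $m_{Q'}$ be the larger of the values of $|z|$ at the ends of $Q'$. Summing over successive subdivisions, we see that on $Q'$ the path differs from its chord by at most $0.05\max_{Q'}|z|$, and hence by at most $0.06\,m_{Q'}$.

Bisect $Q$ repeatedly, stopping at $Q'$ when its chord has length at most $m_{Q'}/2$. The process ends because $z$ does not vanish. On a stopped interval, the path and its chord lie in a disc which misses the origin. On an interval that is not stopped, $\beta_{Q'}$ is at most $3s_{Q'}$ times the length of the chord. The chords of its two halves therefore make angles at most $7s_{Q'}$ with its own chord. By \eqref{flat}, these angles add up to less than $\pi/2$ along any chain of subdivisions.

So the polygon formed by the stopped chords is a graph over the direction of the first chord. It misses a ray from the origin, and its argument oscillates by at most $2\pi$. On each stopped interval the argument of the path differs from that of the chord by at most $\pi$. This proves the claim.

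Each $I\in\mathcal I$ is covered by at most three dyadic intervals with lengths in $(|I|/2,|I|]$. One of them, say $Q$, overlaps $I$ and violates \eqref{flat}. So for some $Q'\subset Q$,
$$
|I|^{-1}\le|Q|^{-1}<10^6s_{Q'}^3/|Q'| .
$$
A given $Q$ is chosen by at most two intervals $I$. For a given $Q'$, the numbers $|Q|^{-1}$ with $Q\supset Q'$ form a geometric progression. Summing gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:winding}]
Choose finitely many Lipschitz maps $F_k:M\to\R^2$ that push $\mu$ to measures of bounded density, and a number $d_1\le d_0/2$, such that on each ball of radius $4d_1$ some $F_k$ is the restriction of a smooth chart defined on a larger ball. To do so, triangulate $M$ with a given point inside a triangle, map each triangle affinely onto a nondegenerate planar one, and use compactness.

Put $z_k=F_k(x_i)-F_k(x_j)$. By Lemma \ref{lem:collision}, almost surely $z_k$ never vanishes. We have $\beta_Q(z_k)\le\beta_Q(F_kx_i)+\beta_Q(F_kx_j)$. Given either path, the position of the other has bounded density, and
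$$
\int_{\R^2}\min(1,\beta/|\xi|)^3\,d\xi=3\pi\beta^2 .
$$
Hence $\EE\,\mathcal N(z_k)<\infty$ by \eqref{haar}.

Consider a time interval on which the two paths have total length at most $d_1$. If $d(x_i,x_j)\ge d_1$ throughout, the oscillation of $\theta=\theta_{ij}$ on the interval is bounded. Otherwise $d(x_i,x_j)\le2d_1$ throughout, and both paths stay in one of the charts. For small $d_1$, the oscillation of $\theta$ then exceeds that of $\arg z_k$ by at most a constant.

So there is a constant $\theta_*$ with the following property. If $\theta$ changes by $\theta_*$ on an interval $I$, then either some $\arg z_k$ oscillates by more than $12\pi$ on $I$, or the total length of the paths on $I$ exceeds $d_1$. In the second case $|I|^{-1}\le C\int_I(|v_i|^2+|v_j|^2)\,dt$.

Let $0=t_0<t_1<\dots<t_m\le1$ be the successive times at which $\theta$ has changed by $\theta_*$. By Lemma \ref{lem:planar},
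$$
\EE\sum_{l<m}(t_{l+1}-t_l)^{-1}\le C\sum_k\EE\,\mathcal N(z_k)+C\,\Et\,|v_i|^2<\infty .
$$
Let $\vartheta$ interpolate $\theta$ linearly at the times $t_0,\dots,t_{m-1},1$, or at $0$ and $1$ if $m=0$. Then $|\vartheta-\theta|\le4\theta_*$, and
$$
\int_0^1\dot\vartheta^2\,dt\le\theta_*^2+4\theta_*^2\sum_{l<m}(t_{l+1}-t_l)^{-1}.
$$
This function has all the required properties.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
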